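\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wid}{\operatorname{wd}}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PRP}[THM]{Proposition}
\newtheorem{EXA}{Example}
\newtheorem{COND}{Condition}

\title[A speed gap in the plane]{A speed gap and a finite-size condition for ballisticity for planar random walk in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a random walk in a uniformly elliptic i.i.d.\ environment on $\Z^2$ is either ballistic or satisfies $|X_n|<n^{1-\epsilon}$ for all large $n$, where $\epsilon>0$ is an absolute constant. It is ballistic if and only if, at one large time $n$, it has probability at least $n^{-2}$ of having travelled distance $n^{1-\epsilon}$. The main estimate holds for every i.i.d.\ law. It gives a criterion of the same form for the non-elliptic walks that satisfy the range condition of Holmes and Salisbury.
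\end{abstract}

\maketitle

\section{Introduction}

A random walk in an i.i.d.\ random environment on $\Z^2$ has a deterministic limiting velocity \cite{ZM,HS14}. Two basic questions are how to recognise that this velocity is non-zero, and how fast the walk can move when it is zero.

For uniformly elliptic environments, the first question has been approached through the effective criteria of Sznitman \cite{Sz} and of Berger, Drewitz and Ram\'irez \cite{BDR}. These ask that the walk leave some large box through a prescribed side with overwhelming probability. A recent preprint \cite{OAI} shows that directional transience implies ballisticity, and \cite{RRSW} deduces that it also implies Sznitman's condition (T). These two results assume something about the whole trajectory, and they give no rate in the statement $X_n=o(n)$ for non-ballistic walks. In one dimension there is no uniform rate.

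\begin{EXA}\label{exa}
For every $a\in(0,1)$ there is a uniformly elliptic i.i.d.\ environment on $\Z$ in which $X_n$ is of order $n^a$ \cite{KKS}.
\end{EXA}

We show that in the plane the exponents close to $1$ do not occur, whatever the strength of the disorder. The reason is that a polynomially small chance of almost linear motion, at a single large time, already forces the exit estimate of \cite{BDR}.

This implication needs no ellipticity. Holmes and Salisbury \cite{HS} proved ballisticity and an invariance principle for non-elliptic walks under two hypotheses: that the forward cluster lies in a cone, and that the range grows polynomially. For $d=2$ we replace the first of these by a condition that is necessary and sufficient, and that concerns finitely many steps of the walk.

\subsection{The model and main results}

Let $\mc E=\{\pm e_1,\pm e_2\}$, and let $\mu$ be any law on probability vectors indexed by $\mc E$. The environment $\omega=(\omega_x)_{x\in\Z^2}$ is i.i.d.\ with marginal $\mu$. Given $\omega$, the walk $X$ steps from $x$ to $x+e$ with probability $\omega_x(e)$. Write $P_y$ for the annealed law of the walk started at $y$, and $P=P_o$.

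We call $x^1$ the \emph{column} and $x^2$ the \emph{row} of $x=(x^1,x^2)$, and $|x|$ is the maximum norm. Let $B(L,H)=\{x:|x^1|<L,\ |x^2|<H\}$. Let $\pi(L)$ be the probability that $X$ fails to leave $B(L,L^3)$ through column $L$, where never leaving counts as failure. Define $\pi_e(L)$ in the same way, with $e\in\mc E$ in place of $e_1$.

\begin{THM}\label{thm:main}
For all $A,M\ge1$ there exist $\epsilon>0$ and $n_0$ such that the following holds for every $\mu$ and $e\in\mc E$. If
\begin{equation}\label{fast}
P\Big(\max_{k\le n}X_k\cdot e\ge n^{1-\epsilon}\Big)\ge n^{-A}
\end{equation}
for some $n\ge n_0$, then $\pi_e(L)\le L^{-M}$ for some integer $L\ge n^{\epsilon}$.
\end{THM}

Theorem \ref{thm:main} covers the laws of Example \ref{exa}, so some assumption is needed to pass to ballisticity. Either of the following will do. Let $R_n$ be the number of sites visited by time $n$.

\begin{COND}\label{c:ell}
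There is a $\kappa>0$ such that $\omega_o(e)\ge\kappa$ almost surely for each $e\in\mc E$.
\end{COND}

\begin{COND}\label{c:range}
Steps along each axis have positive probability, and there are $\alpha,\beta,\gamma,C>0$ such that $P(R_n\le n^\alpha)\le Ce^{-\gamma n^\beta}$ for all $n$.
\end{COND}

Condition \ref{c:range} follows from the range hypothesis of \cite{HS}. For genuinely planar walks with infinite range, it is verified there when $\mu$ is 2-valued, and when some projection of $X$ is a non-degenerate submartingale.

\begin{THM}\label{thm:gap}
Assume Condition \ref{c:ell} or Condition \ref{c:range}. There exist $\epsilon>0$ and $n_1$ for which the following are equivalent.
\begin{itemize}
\item[(a)] $P(\max_{k\le n}|X_k|\ge n^{1-\epsilon})\ge n^{-2}$ for some $n\ge n_1$.
\item[(b)] There is a deterministic $v\ne o$ with $X_n/n\to v$ almost surely, and under $P$ the process $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)$ converges weakly to a Brownian motion, possibly with degenerate covariance.
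\end{itemize}
If they fail, then almost surely $|X_n|<n^{1-\epsilon}$ for all large $n$.

Under Condition \ref{c:ell}, $\epsilon$ is absolute and $n_1$ depends only on $\kappa$. Under Condition \ref{c:range}, $\epsilon$ depends only on $\alpha$, and $n_1$ only on $\alpha,\beta,\gamma,C$.
\end{THM}

Since $\pi_e(L)+\pi_{-e}(L)\ge1$, Theorem \ref{thm:main} has the following consequence, with neither condition assumed.

\begin{COR}
For each $A$ there are $\epsilon>0$ and $n_0$ such that, for every $\mu$ invariant under $e\mapsto-e$ and every $n\ge n_0$,
\[P\Big(\max_{k\le n}|X_k|\ge n^{1-\epsilon}\Big)\le n^{-A}.\]
\end{COR}

Theorem \ref{thm:main} rests on two propositions, which need some definitions. A \emph{crossing} of $[a,b]$ is a path joining columns $a$ and $b$ whose other sites lie strictly between them. The \emph{width} of a finite path $\zeta$ is
\[\wid(\zeta)=1+\min_{f\text{ affine}}\ \max_{p\in\zeta}|p^2-f(p^1)|.\]
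A \emph{scale} is a number $s\in\{1,2,4,\dots\}$.

Consider a triple $(\Xi,a,W)$, where $\Xi$ is any law for the environment in the negative columns, $a\in\R$ and $W\ge1$. Put an independent i.i.d.\ environment with marginal $\mu$ in the other columns, and let $\Gamma$ be the resulting walk from $o$. For a scale $s$, define two events.
\begin{itemize}
\item $S(K)$: $\Gamma$ reaches column $Ks$, and until then it is never $s$ or more columns to the left of an earlier position.
\item $G(C)$: $\Gamma$ reaches column $16s$, until then $|\Gamma^2-a\Gamma^1|\le CW$, and its first crossing of $[5s,6s]$ has width at least $W/C$.
\end{itemize}
We call $s$ a \emph{launching} scale, with parameters $(C,C',\lambda,K,\delta)$, if some triple satisfies
\begin{equation}\label{launch}
P(G(C))\ge\tfrac12,\qquad P(G(C'))\ge1-\lambda,\qquad P(S(K))\ge1-\delta.
\end{equation}
Always $C,C'\ge1$, $\lambda,\delta\in(0,\frac12]$, and $K\ge32$ is a power of $2$. No constant in the next two statements depends on $\mu$.

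\begin{PRP}\label{prp:forward}
For each $\eta\in(0,1)$ there is a function $C_\eta:(0,\frac12]\to[1,\infty)$ with the following property. Given $A,\lambda,K,\delta$, there are $\epsilon>0$ and $n_0$ such that, if \eqref{fast} holds with $e=e_1$ and $n\ge n_0$, then at most $\eta\log_2n$ scales $s\le\sqrt n$ fail to be launching with parameters $(C_\eta(\frac12),C_\eta(\lambda),\lambda,K,\delta)$.
\end{PRP}

\begin{PRP}\label{prp:back}
Given $A,C\ge1$ there is a $\lambda$ such that for every $C'$ there are $K,\delta,m_0$ with the following property. If $m\ge m_0$, and at most $m/512$ scales $s<2^m$ fail to be launching with parameters $(C,C',\lambda,K,\delta)$, then
\[P(X\text{ reaches column }-2^m\text{ by time }2^{Am})\le2^{-Am}.\]
\end{PRP}

Two ideas in the proofs come from earlier work. That a short path must be straight on most scales is the tortuosity principle of Aizenman and Burchard \cite{AB}. Using planarity to make oppositely directed walks meet is the idea of Zerner and Merkl \cite{ZM}. The factorisation of annealed weights on disjoint paths, used in Lemma \ref{lem:meet}, is standard (see e.g.\ \cite{Be}).

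Section \ref{sec:tools} contains two lemmas on meeting paths. Section \ref{sec:main} derives Theorem \ref{thm:main} from the propositions, which are proved in Sections \ref{sec:forward} and \ref{sec:back}. Section \ref{sec:ball} proves Theorem \ref{thm:gap} and says what is left open.

\section{Crossings and meetings}\label{sec:tools}

When the walk first reaches a new column or row, the environment from that line onwards is i.i.d., given the path so far and the environment behind the line. We use this throughout, along with two elementary bounds.

First, for any set $\mc A$ of paths, the quenched Markov property gives
\begin{equation}\label{restart}
P\big(\exists t\le n:(X_{t+k})_{k\ge0}\in\mc A\big)\le(2n+1)^3\sup_yP_y(\mc A).
\end{equation}

Second, suppose that events $A_k,E_k$ are adapted to a filtration $(\mc F_k)$, and that $P(E_k\mid\mc F_{k-1})\ge cP(A_k\setminus E_k\mid\mc F_{k-1})$. Then the partial products of $(1+c1_{A_k})1_{E_k^c}$ form a supermartingale, so
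\begin{equation}\label{super}
P(\text{no $E_k$ occurs, and at least $N$ of the $A_k$ occur})\le(1+c)^{-N}.
\end{equation}

The first lemma says that if $X$ is likely to meet an independent walk with some behaviour, then $X$ has a fair chance of adopting that behaviour.

Fix the environment outside a set $D$, and let $\omega,\omega'$ extend it by independent i.i.d.\ environments on $D$. Let $X$ be a walk in $\omega$ from a fixed site, with a stopping time $T$. Let $\Gamma$ be an independent walk in $\omega'$, with a fixed initial sub-probability distribution. Let $\mc A$ be a set of finite paths, none an initial segment of another, and let $\mc B$ be a set of infinite paths. Assume that if an infinite path begins with $g\in\mc A$, then for each $y\in g\cap D$ its continuation from its first visit to $y$ lies in $\mc B$. Put
\[c=P\big(\Gamma\text{ begins with some }g\in\mc A\text{ that meets }X[0,T]\cap D\ \big|\ X\big).\]

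\begin{LEM}\label{lem:meet}
In this setting,
\[E[c^2]\le8P\big(\exists i\le T:\ X_i\in D,\ (X_{i+k})_{k\ge0}\in\mc B\big).\]
\end{LEM}

\begin{proof}
Define $c_i$ like $c$, with $X[0,i\wedge T]$ in place of $X[0,T]$. Define $\Phi_i$ like $c_i$, but with $\Gamma$ run in $\omega$, conditionally independently of $X$, and with conditioning on $(\omega,X)$. Put $c_{-1}=\Phi_{-1}=0$.

For $i\le T$, the increments $c_i-c_{i-1}$ and $\Phi_i-\Phi_{i-1}$ are sums over the same paths $g$: those that contain $X_i\in D$ and avoid $X[0,i-1]\cap D$. Such a path uses none of the random transition vectors used by the first $i$ steps of $X$. Hence
\[E[\Phi_i-\Phi_{i-1}\mid X_0,\dots,X_i]=c_i-c_{i-1}.\]

Let $u(y)$ be the quenched probability of $\mc B$ from $y$ in $\omega$, and let $u^*$ be the supremum of $u$ over $X[0,T]\cap D$. Stopping $\Gamma$ when it first hits this set shows that $\Phi_i\le u^*$. Therefore
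\[\tfrac12E[c^2]\le E\sum_ic_i(c_i-c_{i-1})=E\sum_ic_i(\Phi_i-\Phi_{i-1})\le E[cu^*],\]
and $E[c^2]\le4E[(u^*)^2]$ by the Cauchy--Schwarz inequality.

Let $p$ be the probability in the statement. Stopping $X$ at its first visit to $D\cap\{u>t\}$ gives $tP(u^*>t)\le p$. Integrating over $t\in(0,1)$ gives $E[(u^*)^2]\le2p$.
\end{proof}

The second lemma is deterministic.

\begin{LEM}\label{lem:contact}
Let $\zeta$ be a crossing of $[0,s]$ and $\chi$ a crossing of $[0,4s]$. Then $\zeta+(h,v)$ meets $\chi$ for at least $s\wid(\zeta)/3$ integer pairs $(h,v)$ with $0\le h<3s$.
\end{LEM}

\begin{proof}
Let $n(h)\ge1$ be the number of such $v$ for a given $h$, and let $N=\sum_hn(h)\ge3s$. Let $U$ be the set of sites in the strip $[0,4s]\times\Z$ that can be joined to arbitrarily low rows within the strip without meeting $\chi$. By planarity, $U$ contains all sufficiently low sites of the strip and no sufficiently high ones. So we may define
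\[\psi(x)=\lim_{k\to\infty}\big(\#\{y\ge-k:(x,y)\in U\}-k\big).\]
For $p,q\in\zeta$,
\[\sum_v\big[1_U(p+(h,v))-1_U(q+(h,v))\big]=\big(\psi(h+p^1)-p^2\big)-\big(\psi(h+q^1)-q^2\big).\]
A term on the left is non-zero only if $\zeta+(h,v)$ meets $\chi$. Thus there are numbers $g(h)$ with
\begin{equation}\label{fit}
|p^2-\psi(h+p^1)-g(h)|\le n(h)\qquad\text{for all }p\in\zeta.
\end{equation}

Choose $h_0\in[0,s)$ and $h_1\in[2s,3s)$ with $n(h_0)+n(h_1)\le N/s$. Let $\Psi(x)$ be the average of $\psi(h+x)$ over $h_0\le h<h_1$. Averaging \eqref{fit} shows that $p^2-\Psi(p^1)$ is within $N/s$ of a constant on $\zeta$. Since $\zeta$ meets every column of $[0,s]$, \eqref{fit} also shows that
\[\Psi(x+1)-\Psi(x)=\frac{\psi(h_1+x)-\psi(h_0+x)}{h_1-h_0}\]
is within $N/s^2$ of a constant for $0\le x<s$. So $\Psi$ is within $N/s$ of an affine function on $[0,s]$. Hence $\wid(\zeta)\le1+2N/s\le3N/s$.
\end{proof}

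\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We may take $e=e_1$. Put
\[\theta=\frac1{30(M+5)},\qquad m=\lfloor\theta\log_2n\rfloor,\qquad r=2^m,\qquad\eta=\frac{\theta}{600}.\]
Let $C=C_\eta(\frac12)$. Take $\lambda$ from Proposition \ref{prp:back}, applied with $3/\theta$ in place of $A$. Let $C'=C_\eta(\lambda)$, and take $K,\delta$ from the same proposition. Finally take $\epsilon$ from Proposition \ref{prp:forward}, decreased if necessary so that $\epsilon\le\theta/2$. Assume \eqref{fast}, with $n$ large in terms of $A$ and $M$.

We bound the three ways in which $X$ can fail to leave $B=B(r,r^{14})$ through column $r$.

\medskip\noindent\emph{Leaving to the left.} The two propositions give
\begin{equation}\label{left}
P(X\text{ reaches column }-r\text{ by time }n^2)\le n^{-2}.
\end{equation}

\noindent\emph{Staying too long.} Let $N=\lfloor n^{1-\epsilon}/4r\rfloor$, and let $\sigma_k$ be the hitting time of column $4rk$. For $0\le k<N$ define, on $\{\sigma_k<\infty\}$,
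\[A_k=\{\sigma_{k+1}-\sigma_k\le r^2\},\qquad E_k=\{\sigma_{k+1}-\sigma_k>n\}.\]
On the event in \eqref{fast}, no $E_k$ occurs. At least $N/2$ of the $A_k$ occur, because $n/r^2\le N/2$.

Let $p$ be the probability that $X$ stays in $B$ for $n^2$ steps. Since $|B|\le n/2$, such a walk makes $n$ consecutive steps in $B$ without visiting a new site.

Apply Lemma \ref{lem:meet} to the walk from time $\sigma_k$, with $D=\{x^1\ge4rk\}$, and with $T$ the hitting time of column $4rk+r$. Start $\Gamma$ at a site $y$ of that column. Let $\mc A$ consist of the paths from $y$ within $y+B$, stopped on first completing $n$ consecutive steps without a new site. Let $\mc B$ be the set of paths that stay fewer than $2r$ columns from their start for $n$ steps. The event on the right of the lemma implies $E_k$. Also $c\ge p$ when $X_T=y$. On $A_k$ there are at most $3r^2$ possible values of $X_T$. Summing over them gives
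\[p^2P(A_k\mid X[0,\sigma_k])\le24r^2P(E_k\mid X[0,\sigma_k]).\]
By \eqref{super}, $n^{-A}\le(1+p^2/24r^2)^{-N/2}$. Therefore
\begin{equation}\label{stay}
p\le n^{-1/3}.
\end{equation}

\noindent\emph{Leaving through the top or bottom.} Let $b$ be the probability that $X$ reaches column $4r$ within $r^2$ steps without visiting a negative column. On $A_k$, consider the last visit to column $4rk$ before $\sigma_{k+1}$. A union bound over its time and place gives $P(A_k\mid X[0,\sigma_k])\le3r^4b$. If $3r^4b\le1/16$, then at least $N/2$ of the $A_k$ occur with probability at most $2^N16^{-N/2}<n^{-A}$. This contradicts \eqref{fast}, so $b\ge r^{-5}$.

Suppose that $X$ first reaches row $3r^2k$, where $k\ge0$, without having left $\{|x^1|<r\}$. Let $q$ be the conditional probability that it also reaches row $3r^2(k+1)$ without leaving this strip. Apply Lemma \ref{lem:meet} with $D=\{x^2\ge3r^2k\}$, and with $T$ the exit time from $\{|x^1|<r,\ x^2<3r^2(k+1)\}$. Start $\Gamma$ at $(-r,3r^2k+r^2+1)$. Let $\mc A$ consist of the paths from there that reach column $r$ within $r^2$ steps without going left of column $-r$, stopped on arrival. Let $\mc B$ be the set of paths that reach column $r$ before row $3r^2(k+1)$.

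The paths in $\mc A$ have total probability at least $b$, and they stay strictly between the two rows. If $X$ reaches the upper row within the strip, then it meets every one of them. Hence $b^2q\le8(1-q)$, so $q\le1-r^{-10}/9$. The same argument applies downwards. Therefore
\begin{equation}\label{side}
P(X\text{ leaves $B$ through the top or bottom})\le2e^{-r^2/30}.
\end{equation}

By \eqref{left}, \eqref{stay} and \eqref{side}, the walk fails to leave $B$ through column $r$ with probability at most $2n^{-1/3}$.

Let $L=r^7\ge n^\epsilon$. Suppose that $L/r$ times in succession the walk leaves the translate of $B$ centred at its position through the right side. Then it leaves $B(L,L^3)$ through column $L$. A union bound over the site at which the first failed attempt starts gives $\pi(L)\le8L^4n^{-1/3}\le L^{-M}$. \qed

\section{Proof of Proposition \ref{prp:forward}}\label{sec:forward}

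In this section crossings run from left to right. Put
\[D_0=1280/\eta,\qquad C_\eta(\lambda)=8\cdot2^{240D_0/\lambda}.\]
Let $B=2^b$, where $b$ is a large integer to be chosen in terms of $\eta,A,\lambda,K,\delta$. Let $\epsilon=\eta/(160Bb)$. Let $L=B^q=2^m$ be the largest power of $B$ not exceeding $n^{1-\epsilon}$. For large $n$ we have $\sqrt n<L$ and $n\le L^{1+2\epsilon}$.

Suppose that at least $\eta m$ scales $2^k<L$ are not launching. We show that any path reaching column $L$ by time $n$ contains a time from which it does something very unlikely. Fix such a path.

\medskip\noindent\emph{Nested crossings.} We assign a crossing $\gamma_J$ to each $B$-adic interval $J\subset[0,L]$. For $J=[0,L]$ take the first crossing. For each of the $B$ children $J'$ of $J$, let $\gamma_{J'}$ be a crossing of $J'$ within $\gamma_J$ that has the fewest steps.

Call $J$ \emph{straight} if $\gamma_J$ crosses each child exactly once. In that case $\gamma_J$ is never $2|J|/B$ or more columns to the left of an earlier position, since it would then cross some child twice.

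Let $t_J$ be the number of steps of $\gamma_J$. Distinct crossings of children use disjoint sets of steps. So the inequality of arithmetic and geometric means gives
\[\log_2\frac{t_J}{|J|}\ge\frac1B\sum_{J'}\log_2\frac{t_{J'}}{|J'|}+\frac1B1\{J\text{ is not straight}\}.\]
For $1\le g\le q$, let $f_g$ be the fraction of intervals of generation $g$, meaning of length $B^g$, that are not straight. Averaging and summing the last inequality gives
\begin{equation}\label{straight}
\sum_gf_g\le B\log_2(n/L)\le2\epsilon Bm=\eta q/80.
\end{equation}

Next we extend the assignment to the other dyadic intervals. Let $I\subset J$ be dyadic, with $J$ a $B$-adic interval and $|J|/B<|I|<|J|$. If $J$ is straight, let $\gamma_I$ be the unique crossing of $I$ within $\gamma_J$. Otherwise let $\gamma_I=\gamma_J$. The paths $\gamma_I$ are nested.

Let $\rho_k$ be the average of $\log_2\wid(\gamma_I)$ over dyadic $I$ of length $2^k$. Then $0\le\rho_0\le\dots\le\rho_m\le2m$, so
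\begin{equation}\label{widths}
\sum_{k\le m-5}(\rho_{k+5}-\rho_k)\le10m.
\end{equation}

\noindent\emph{Choice of scales and of a starting time.} From the non-launching exponents $k$, discard those whose residue modulo $b$ is outside $[1,(1-\eta/4)b]$. Then discard those with $\rho_{k+5}-\rho_k>40/\eta$. For large $b$, \eqref{widths} shows that at least $\eta m/4$ exponents remain. So at least $\eta q/4$ generations $g$ have a remaining exponent in $[(g-1)b,gb)$. By \eqref{straight}, at least $\eta q/8$ of these generations have $f_g\le1/10$.

For each of these generations fix one such exponent $k$, and put $s=2^k$. The intervals $J$ of that generation satisfy
\[2|J|/B\le s\le|J|B^{-\eta/4}.\]
For dyadic $I$ of length $32s$, let $D(I)$ be the maximum of $\log_2(\wid(\gamma_I)/\wid(\gamma_{I'}))$ over its $32$ dyadic subintervals $I'$ of length $s$. The average of $D(I)$ is at most $32(\rho_{k+5}-\rho_k)\le D_0$.

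Call $J$ \emph{regular} if it is straight and the average of $D(I)$ over its right half is at most $20D_0$. At least $8/10$ of the intervals of the generation are regular. By averaging, some unit interval $[h,h+1]$ lies in the left half of a regular $J$ in at least $\eta q/20$ of the generations. The right halves of these intervals $J$ are disjoint. Let $\tilde X$ be the path from the time at which $\gamma_{[h,h+1]}$ starts.

In the right half of each of these $J$, take every $(K/32)$th interval $I$ of length $32s$. Choose the residue class with the least average of $D(I)$, and drop its last member. Call each remaining pair $(s,x)$, with $x$ the midpoint of $I$, a \emph{test}. The ranges $[x,x+Ks]$ lie in the right halves and have disjoint interiors. The total number $N$ of tests satisfies
\begin{equation}\label{tests}
N\ge\frac{\eta qB^{\eta/4}}{80K},
\end{equation}
and the average of $D(I)$ over all tests is at most $40D_0$.

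\medskip\noindent\emph{The path passes almost all tests.} For a test $(s,x)$, let $W$ be the width of the first crossing of $[x-16s,x]$ by $\tilde X$. Let $a$ be the slope of a best fitting line for that crossing, chosen by a fixed rule. We apply the definitions of $S$ and $G$ to $\tilde X$ from its first visit to column $x$, with that site as origin.

Since $J$ is straight, $S(K)$ holds. We claim that $G(8\cdot2^{D(I)})$ also holds. By uniqueness of crossings in $\gamma_J$, the first crossing of $[x-16s,x]$ is the initial part of $\gamma_I$. The rest of $\gamma_I$ runs from the first visit to column $x$ to the first visit to column $x+16s$.

Put $w=\wid(\gamma_I)$, so that $W\le w\le2^{D(I)}W$. The best fitting lines of $\gamma_I$ and of its initial part differ by at most $2w$ on $[x-16s,x]$, hence by at most $6w$ on $I$. So $\gamma_I$ stays within $8w$ of the line of slope $a$ through its first site in column $x$. Moreover the crossing of $[x+5s,x+6s]$ has width at least $2^{-D(I)}W$. This proves the claim.

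By Markov's inequality, for each $\lambda'\in\{\frac12,\lambda\}$ the event $G(C_\eta(\lambda'))$ fails in at most $\lambda'N/6$ tests.

\medskip\noindent\emph{This is unlikely.} Now fix a site $y$ and a list of tests that could arise with $\tilde X_0=y$, and run the walk under $P_y$. At its first visit to the column of a test, $a$ and $W$ are determined. Given the path so far, the continuation is the walk $\Gamma$ of a triple $(\Xi,a,W)$, with $\Xi$ the conditional law of the environment behind. The scale is not launching, so one of the three inequalities \eqref{launch} fails. Call the first one that fails the \emph{type} of the test. The type is known when the test begins.

Fix a type, and let $\lambda'\in\{\frac12,\lambda,\delta\}$ be its parameter. In a test of this type, the corresponding event fails with conditional probability at least $\lambda'$. If $N'$ counts the tests of this type and $F$ the failures among them, then $\exp((1-e^{-1})\lambda'N'-F)$ is a supermartingale. Hence
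\[P_y(N'\ge N/3,\ F\le\lambda'N/6)\le e^{-\lambda'N/25}.\]
The path $\tilde X$ lies in this event for one of the three types.

Given $y$, a list of tests is determined by the generations used, with an exponent and a residue class for each. So there are at most $(1+bK)^q$ lists. By \eqref{restart} and \eqref{tests}, the probability in \eqref{fast} is at most
\[3(2n+1)^3(1+bK)^q\exp\Big(-\frac{(\lambda\wedge\delta)\,\eta\,qB^{\eta/4}}{2000K}\Big).\]
Since $n\le B^{2q}$, this is less than $n^{-A}$ when $b$ is large enough. This contradicts \eqref{fast}. \qed

\section{Proof of Proposition \ref{prp:back}}\label{sec:back}

Put
\[c_1=\frac1{2700C^2},\qquad c_0=\frac{c_1^2}{8(2C'+27)}.\]
Write $K=2^k$, with $k$ large and even. We first show that a walk moving left is often thrown far to the right, provided that it visits good sites. We then show that every long leftward crossing visits many good sites without being thrown back.

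\medskip\noindent\emph{Good sites.} An \emph{$s$-block} is an interval of columns $[x,x+16s]$ with $x\in16s\Z$. Its \emph{core} is $[x+4s,x+5s]$. If $s$ is not launching, we declare all sites in cores to be \emph{bad} at scale $s$.

If $s$ is launching, fix a triple $(\Xi,a,W)$ satisfying \eqref{launch}, and let $R=\lceil CW\rceil$. For a given block, write $\hat z=z^2-a(z^1-x)$. For $j\in\Z$ let
\[U_j=\{y:\ x\le y^1<x+3s,\ (j-12)R\le\hat y<(j+13)R\},\]
a set of $75sR$ sites. Let $\Gamma_j$ be a walk from a uniformly chosen $y\in U_j$, in the following environment:
\begin{itemize}
\item left of column $y^1$, an independent sample of $\Xi$ translated to $y$;
\item in columns $[y^1,x+13s]$, an independent i.i.d.\ environment;
\item right of column $x+13s$, the environment $\omega$.
\end{itemize}
After averaging over $\omega$, $\Gamma_j-y$ has the law of the walk $\Gamma$ in \eqref{launch}.

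Let $z$ be a site in the core, with $jR\le\hat z<(j+1)R$. Call $z$ \emph{good} at scale $s$ if, given $\omega$, each of $G(C')$ and $S(K)$ fails for $\Gamma_j-y$ with probability at most $c_1$. Otherwise call it bad.

By Markov's inequality, the first requirement fails with probability at most $\lambda/c_1$. It depends only on columns whose distance to the right of $z$ is in $(8s,16s]$, so these failures are independent over scales. The second requirement fails with probability at most $\delta/c_1$, and depends only on distances in $(8s,Ks]$. These failures are independent over scales whose exponents are congruent modulo $k$.

At most $m/512$ scales are not launching. So a given site is bad at more than $m/256$ scales $s<2^m$ with probability at most
\[2^m(\lambda/c_1)^{m/1024}+k2^m(\delta/c_1)^{m/(1024k)}.\]
We choose $\lambda$ in terms of $A,C$, and $\delta$ in terms of $A,C,K$, so that for large $m$,
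\begin{equation}\label{fewbad}
P\big(\text{some $|z|\le2^{Am}$ is bad at more than $m/256$ such scales}\big)\le\tfrac122^{-Am}.
\end{equation}
The value of $K$ is chosen at the end, in terms of $A$ and $c_0$.

\medskip\noindent\emph{One block.} Fix a block at a launching scale, and let $X$ start to its right. Let $\mc F$ be generated by the path up to its first visit to column $x+16s$, together with the environment right of column $x+13s$. Define two events for the walk from that visit on.
\begin{itemize}
\item $H$: it visits a good site of the core, no later than its first visit to column $x+4s$.
\item $E$: it reaches column $x+Ks$ before column $x+3s$.
\end{itemize}

\begin{LEM}\label{lem:block}
$P(E\mid\mc F)\ge c_0P(H\setminus E\mid\mc F)$.
\end{LEM}

\begin{proof}
Condition on $\mc F$, and count time from the first visit to column $x+16s$. Let $T$ be the hitting time of column $x+4s$ or column $x+Ks$. Let $D$ consist of the columns $[x+4s,x+13s]$.

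Let $\mc A_j$ be the set of paths that start in $D$, are stopped on reaching column $x+Ks$, and satisfy the following:
\begin{itemize}
\item they avoid column $x+3s$;
\item their first site $w$ in column $x+14s$ has $|\hat w-jR|\le(13+C')R$;
\item after visiting $w$ they do not return to $D$.
\end{itemize}
Let $\mc B_j$ be the set of infinite paths beginning with a member of $\mc A_j$. Let $E_j$ be the event that the continuation of $X$ from some time $i\le T$ lies in $\mc B_j$. Then $E_j\subset E$.

On $E_j$, the site $w$ does not depend on $i$ or $j$. Indeed, stop $X$ at column $x+Ks$. Then $w$ is its first site in column $x+14s$ after its last visit to $D$. So at most $2C'+27$ of the $E_j$ occur together.

Let $\bar c_j$ be the conditional probability, given $X[0,T]$, that the continuation of $\Gamma_j$ from its first visit to column $x+4s$ begins with a member of $\mc A_j$ that meets $X[0,T]\cap D$.

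To bound $\bar c_j$, let $\Gamma_j$ use $\omega$ in the columns $[y^1,x+4s)$, and condition on $\omega$ left of column $x+4s$. The law of the first site of $\Gamma_j$ in column $x+4s$ is then fixed. Paths in $\mc A_j$ do not use the sample of $\Xi$, so Lemma \ref{lem:meet} applies. Since $X[0,T]$ is independent of $\omega$ left of column $x+4s$, averaging the variable $c$ of that lemma over this part of $\omega$ gives $\bar c_j$. By Jensen's inequality,
\begin{equation}\label{ltwo}
\sum_jE[\bar c_j^{\,2}]\le8\sum_jP(E_j)\le8(2C'+27)P(E).
\end{equation}

It remains to show that some $\bar c_j$ is at least $c_1$ on $H\setminus E$. On this event $X$ visits a good site $z$ by time $T$. Choose $j$ with $jR\le\hat z<(j+1)R$. Let $\xi$ be the part of $X$ that leads to $z$ from the preceding visit to column $x+9s$. It lies in the columns $[x+4s,x+9s]$. We claim that, with conditional probability at least $3c_1$, $\Gamma_j$ meets $\xi$ before it has advanced $10s$ columns.

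This initial part of $\Gamma_j$ does not use $\omega$. So it is a translate by $y$ of a random path that is independent of $y$ and of $X$. With probability at least $\frac12$, that path advances $10s$ columns while staying within $R$ of the line of slope $a$, and its first crossing $\zeta$ of $[5s,6s]$ has width at least $W/C$. Fix such a path. There are two cases.

Suppose first that $|\hat p-\hat z|\le10R$ for all $p\in\xi$. The path $\xi$ contains a crossing of $[x+5s,x+9s]$. By Lemma \ref{lem:contact}, there are at least $sW/(3C)$ sites $y$ with $x\le y^1<x+3s$ for which $\zeta+y$ meets $\xi$. Each has $|\hat y-\hat z|\le11R$, and so lies in $U_j$. As $R\le2CW$, they form a fraction at least $1/(450C^2)=6c_1$ of $U_j$.

Otherwise, suppose that some $p\in\xi$ has $\hat p>\hat z+10R$, the other sign being symmetric. If $\hat z+R<\hat y\le\hat z+9R$, the path translated to $y$ contains a crossing of $[x+4s,x+9s]$ that passes above $z$ and below $p$. By planarity it meets $\xi$. These $y$ form a fraction $8/25\ge6c_1$ of $U_j$. This proves the claim.

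If $\Gamma_j-y$ satisfies $S(K)$ and $G(C')$, then the continuation of $\Gamma_j$ from column $x+4s$ begins with a member of $\mc A_j$. Since $z$ is good, $\bar c_j\ge3c_1-2c_1=c_1$. The lemma now follows from \eqref{ltwo}.
\end{proof}

\noindent\emph{Many blocks.} From now on crossings run from right to left. Suppose that $X$ reaches column $-2^m$ by time $2^{Am}$, and that the event in \eqref{fewbad} does not occur. We construct nested crossings, beginning with the first crossing of $[-2^m,0]$.

Let $\gamma$ be the current crossing, of a dyadic interval $I$ of length $\ell\ge K$. Consider the $k/2$ scales $s\in[\ell/K,\ell/\sqrt K)$. Call an $s$-block in the left half of $I$ \emph{marked} if $\gamma$ visits a good site of its core no later than its first visit to the left edge of that core. Divide $I$ into $K$ equal subintervals. The next crossing is chosen by one of two rules.
\begin{itemize}
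\item[(i)] If, for one of these scales, at least half of the blocks in the left half of $I$ are marked, record that scale. Pass to the first crossing by $\gamma$ of the rightmost subinterval.
\item[(ii)] Otherwise, at each of the $k/2$ scales, the cores of unmarked blocks cover at least $1/32$ of the left half of $I$. So some subinterval lies in such a core for at least $k/64$ of the scales. Pass to the first crossing by $\gamma$ of that subinterval.
\end{itemize}
In case (ii), every site of the new crossing is bad at those $k/64$ or more scales, because the crossing is complete by the time $\gamma$ reaches the left edge of each of those cores.

There are $\lfloor m/k\rfloor$ steps. Let $t$ be the time at which the final crossing starts. The site $X_t$ lies on all the crossings, and different steps use different scales. Since $X_t$ is bad at no more than $m/256$ scales, there are at most $m/(4k)$ steps of kind (ii). So for large $m$ there are at least $m/(2k)$ steps of kind (i).

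For each step of kind (i), list the blocks of the recorded scale in the left half of $I$. At least $\sqrt K/64$ of them are marked. The listed blocks from all the steps have disjoint interiors and lie to the left of $X_t$.

At such a step, $t$ comes before the first visit of $\gamma$ to the left half of $I$. So the walk from time $t$ satisfies $H$ for every marked block. It satisfies $E$ for no listed block, because $Ks\ge\ell$ and $\gamma$ does not return to the right end of $I$.

The list of blocks is determined by $X_t$ and the set of recorded scales, for which there are at most $2^m$ choices. For a fixed starting site and list, take the blocks from right to left. Their $\sigma$-fields $\mc F$ increase, and the events $H,E$ of one block are measurable for the next. So Lemma \ref{lem:block} lets us apply \eqref{super}. With \eqref{restart} and \eqref{fewbad}, the probability in the proposition is at most
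\[\tfrac122^{-Am}+(2^{Am+1}+1)^3\,2^m\,(1+c_0)^{-\sqrt K\,m/(128k)}.\]
This is at most $2^{-Am}$ once $K$ is large in terms of $A$ and $c_0$. \qed

\section{Ballisticity in the elliptic and non-elliptic cases}\label{sec:ball}

\noindent\emph{Proof of Theorem \ref{thm:gap}.} Clearly (b) implies (a). If (a) fails, the almost sure bound follows from the Borel--Cantelli lemma.

Assume (a). After a rotation, \eqref{fast} holds with $e=e_1$ and $A=3$. Take $\epsilon$ from Theorem \ref{thm:main}, for the value of $M$ specified below. Then $\pi(L)\le L^{-M}$ for some $L\ge n_1^\epsilon$, which we make as large as needed by the choice of $n_1$.

\medskip\noindent\emph{Under Condition \ref{c:ell}.} We use the theorem of \cite{BDR}, in the centred-box formulation of \cite{CR} (see also \cite[Section 2]{RRSW}). For $d=2$ it implies the following: if $\pi(L)\le L^{-M}$ for some $M\ge35$ and some $L$ above a threshold depending on $\kappa$, then Sznitman's condition $(\mathrm T')$ holds. By \cite{Sz}, $(\mathrm T')$ implies a non-zero velocity and the annealed invariance principle. So $M=40$ suffices.

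\medskip\noindent\emph{Under Condition \ref{c:range}.} We adapt the renormalisation of \cite{BDR}, with a bound on exit times in place of ellipticity. We may assume $\alpha\le1$. Take $M=200/\alpha$, and let $T_N=\lceil N^{5/\alpha}\rceil$. For large $N$ the box $B(N,N^3)$ has at most $N^5$ sites. So the probability that the walk stays in it until time $T_N$ is stretched exponentially small in $N$.

Let $L^2\le N\le L^4$. Then $N^5$ and $T_N$ are at most $L^{M/4}$. A \emph{move} is the walk from a site $y$ until it leaves $y+B(L,L^3)$. It \emph{succeeds} if it leaves on the right. Call $y$ \emph{poor} if the quenched probability that this move fails exceeds $L^{-M/2}$. Each site is poor with probability at most $L^{-M/2}$. Cut the walk into successive moves. Each of the following events has probability at most $L^{-17M/4}$:
\begin{itemize}
\item $B(N,N^3)$ contains $17$ poor sites with disjoint boxes;
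\item among the first $T_N$ moves, $17$ start at sites that are not poor and fail.
\end{itemize}

Suppose that neither occurs, and that the walk leaves $B(N,N^3)$ by time $T_N$. The poor sites of this box are covered by $16$ rectangles with sides $4L$ and $4L^3$. Follow the starting points of the moves up to the exit. On entering one of these rectangles, skip to the last starting point in it. This writes the exit point as a sum of some number $j$ of successful moves and at most $50$ other increments, each at most $4L$ horizontally and $4L^3$ vertically.

The exit column is therefore at least $(j-200)L$, which forces $j\le N/L+200$. The exit row has absolute value at most $(j+200)L^3<N^3$. So the walk leaves through column $N$. For large $L$ this gives $\pi(N)\le L^{-4M}\le N^{-M}$. By induction,
\begin{equation}\label{allscales}
\pi(N)\le N^{-M}\qquad\text{for all }N\ge L^2.
\end{equation}

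Now ask the walk to leave $B(N,N^3)$ on the right. After each exit, in column $n$ say, ask it to leave the translate of $B(\lfloor n/2\rfloor,\lfloor n/2\rfloor^3)$ centred at its position on the right. There are $O(n^3)$ possible positions in column $n$. So by \eqref{allscales} one of these demands fails with probability $O(N^{3-M})$. If none fails, then $X_k^1\to\infty$, and the walk stays in positive columns after reaching column $N$.

Hence $X$ is almost surely transient in direction $e_1$. Moreover, the probability that it reaches column $N$ and later visits a negative column is $O(N^{3-M})$.

Let $\mc T_1$ be the first regeneration time in direction $e_1$, as constructed in \cite{SZ} and, without ellipticity, in \cite[Section 2]{HS}. In that construction, the column of $X_{\mc T_1}$ is at most one plus a sum of a geometric number of i.i.d.\ terms. Each term is one plus the largest column reached before a first visit to a negative column, conditioned on such a visit occurring. So $X^1_{\mc T_1}$ has finite moments of all orders below $M-3$. It follows that
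\begin{align*}
P(\mc T_1>T_N)&\le P(X^1_{\mc T_1}>N)+\pi(N)+P\big(X[0,T_N]\subset B(N,N^3)\big)\\
&=O(N^{4-M}),
\end{align*}
and therefore $E[\mc T_1^2]<\infty$.

The two lemmas of \cite[Section 2]{HS} apply to genuinely planar walks with infinite range that are transient in a direction. They state that the velocity is non-zero and the annealed invariance principle holds if $\mc T_1$ has a finite second moment, conditionally on the walk never backtracking. This gives (b). \qed

\medskip

The exponent $\epsilon$ produced by this proof is extremely small, and we have not tried to optimise it. Planarity is essential in Lemmas \ref{lem:contact} and \ref{lem:block} and in \eqref{side}, so we make no claim for $d\ge3$. Condition (a) of Theorem \ref{thm:gap} is a polynomial inequality in finitely many moments of $\mu$, but it is not a simple one-site condition like those of \cite{HS}. The conjecture of \cite{HS} that the planar orthant walk is recurrent at $p=\frac12$ is not settled here.

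\end{document}
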